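\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,esint,hyperref}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\loc}{loc}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title{Boundary value problems in Lipschitz domains\\for the polyharmonic equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the classical Dirichlet problem for $\Delta^2$ fails in some bounded Lipschitz domains of $\R^d$, for every $d\geq 9$: smooth data can produce an unbounded solution. The same holds for $\Delta^m$, $m\geq 3$, when $d\geq 2m+4$. We also prove that the Wiener test for $\Delta^m$ is false in every dimension beyond those covered by Maz'ya's theorem, which answers a question of his.

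In the positive direction, we solve the $L^p$ Dirichlet problem for $\Delta^2$ for $2-\e<p<3+\e$, and the Regularity problem for $\frac32-\e<p<2+\e$, in Lipschitz domains of every dimension. The ranges known before shrink to a neighborhood of $p=2$ as $d\to\infty$.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the equation
\[
(-\Delta)^mu=0,\qquad m\geq 2,
\]
in a bounded Lipschitz domain $\Omega\subseteq\R^d$, $d\geq3$. For $F\in C^\infty(\R^d)$, the \emph{solution with data $F$} is the unique solution in $F+W_0^{m,2}(\Omega)$. The \emph{classical Dirichlet problem} asks whether it is continuous in $\overline\Omega$. For $m=2$ we also consider the \emph{Dirichlet problem} $D_p$:
\[
\left\{\begin{array}{c l}
\Delta^2u=0,&{\rm in}\,\,\Omega\\
(u,\nabla u)=(f_0,f_1),&{\rm on}\,\,\partial\Omega\\
\|(\nabla u)^*\|_{L^p(\partial\Omega)}<\infty.
\end{array}\right.
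\]
Here $(\nabla u)^*$ is the nontangential maximal function, boundary values are nontangential, and $(f_0,f_1)$ lies in the $L^p(\partial\Omega)$ closure of the pairs $(F,\nabla F)|_{\partial\Omega}$. In the \emph{Regularity problem} $R_p$ the closure is taken in $W^{1,p}(\partial\Omega)$, and one requires $(\nabla^2u)^*\in L^p(\partial\Omega)$.

Our starting point is the work of Sakellaris \cite{Sak} on second order equations with drifts, where the $L^2$ problems are solved by Rellich estimates. There the maximum principle adds three conclusions, none of which depends on the dimension: a pointwise bound for Green's function, solvability of the classical Dirichlet problem, and a wide range of exponents $p$. Rellich estimates also solve the $L^2$ problems for $\Delta^m$ \cite{DKV,Ver,PV95}. But there is no maximum principle, and in high dimensions it has not been known whether any of the three conclusions survives.

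We show that the first two do not. Set
\[
d_2=8,\qquad d_m=2m+3\quad{\rm for}\,\,m\geq 3.
\]

\begin{thm}\label{Main1}
Let $m\geq 2$ and $d>d_m$. There are a bounded Lipschitz domain $\Omega\subseteq\R^d$ with $0\in\partial\Omega$, a function $g\in C_c^\infty(\Omega)$, and $c,\gamma>0$, such that the solution $u\in W_0^{m,2}(\Omega)$ of $(-\Delta)^mu=g$ satisfies
\[
\fint_{\Omega\cap B_r}|u|\geq cr^{-\gamma},\qquad 0<r<1.
\]
In particular, some solution with smooth data is unbounded, and Green's function of $\Omega$ satisfies no estimate $|G(x,y)|\leq C|x-y|^{2m-d}$.
\end{thm}

A boundary point $0$ of a bounded open set $\Omega$ is \emph{regular} if $u(x)\to0$ as $x\to 0$, whenever $u\in W_0^{m,2}(\Omega)$ and $(-\Delta)^mu\in C_c^\infty(\Omega)$. Maz'ya \cite{Maz79,MazDuke} proved that, for $2m<d<d_m$, this is equivalent to the Wiener condition
\begin{equation}\label{eq:Wiener}
\int_0^1\frac{\capa(\overline{B_r}\setminus\Omega)}{r^{d-2m}}\,\frac{dr}{r}=\infty.
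\end{equation}
His proof uses a weighted positivity property of $\Delta^m$ which is lost when $d\geq d_m$, and he asked whether the theorem remains true in those dimensions \cite{MazICM}. The answer is negative in all of them.

\begin{thm}\label{Main2}
Let $m\geq 2$ and $d\geq d_m$. There is a bounded domain in $\R^d$ which satisfies \eqref{eq:Wiener} at an irregular boundary point. Unless $(m,d)=(2,8)$, the corresponding solution is unbounded. Consequently, for $d>2m$, the Wiener test for $\Delta^m$ is valid if and only if $d<d_m$.
\end{thm}

The third conclusion does survive for the bilaplacian, although solutions may be unbounded.

\begin{thm}\label{Main3}
Let $\Omega\subseteq\R^d$, $d\geq3$, be a bounded Lipschitz domain with connected boundary. There is $\e=\e(\Omega)>0$ such that, for $\Delta^2$, the problem $D_p$ is uniquely solvable for $2-\e<p<3+\e$, and $R_p$ is uniquely solvable for $\frac32-\e<p<2+\e$.
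\end{thm}

We refer to \cite{BM} for a survey of earlier work, and to \cite{MM} for the sharp pointwise theory in arbitrary domains when $d\leq 2m+1$. For $d<d_m$ every point of a Lipschitz boundary is regular, by \cite{MazDuke} and Sobolev's embedding. The closest predecessor of theorem \ref{Main1} is the example of Maz'ya and Nazarov \cite{MN}, in which the vertex of a cone is irregular for an anisotropic fourth order operator. That example does not apply to powers of the Laplacian.

For $\Delta^2$, the problem $D_p$ was known to be solvable for $2-\e<p<\infty$ if $d=3$ \cite{PV92}, for $2-\e<p<6+\e$ if $d=4$, and for $2-\e<p<4+\e$ if $5\leq d\leq7$ \cite{ShenNS}. For $d\geq 8$, Shen \cite{ShenBih} obtained
\[
2-\e<p<2+\frac{4}{d-\lambda_d}+\e,\qquad \lambda_d=\frac{d+10+2\sqrt{2(d^2-d+2)}}{7}.
\]
The number $2+4/(d-\lambda_d)$ is smaller than $3$ for $d\geq 12$, and it tends to $2$. More is known in convex and quasiconvex domains \cite{KS,Zhuge}. The range $p<4+\e$ for $d\leq7$ is deduced from H\"older continuity at the boundary, and theorem \ref{Main1} shows that this route is closed for $d\geq 9$.

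Two questions are not settled here. Theorem \ref{Main1} leaves out the single dimension $d=d_m$. Also, since $D_p$ can fail for any $p>4$ when $d\geq5$ \cite{PV92}, theorem \ref{Main3} places the optimal exponent in $[3,4]$, but does not determine it.

\subsection{Summary}
Section 2 fixes the notation and lists the results that we quote.

Section 3 contains the a priori estimates. We first show that a solution which is close to a constant stays so at smaller scales, as long as the complement of the domain lies in a thin tube. We then prove a cubic estimate for $\Delta^2$. We write the solution as a difference $f_+-f_-$ of two positive Newtonian potentials, and test the equation with $f_+^2-f_-^2$. The mixed terms turn out to have a favorable sign. The remaining terms are handled by the $L^3$ dissipativity of fourth order operators on nonnegative functions, an idea of Langer and Maz'ya \cite{LM}. Nonlinear operations on positive potentials are familiar from capacitary inequalities \cite{AH}.

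Section 4 identifies the mechanism behind the counterexamples. A fine array of small balls on a sphere forces a function to vanish on the sphere, but leaves its normal derivative free. This is a limit of the type studied in \cite{CM}. The resulting obstacle turns a constant field outside into a field of opposite sign at the center. The new field is at least as large as the old one exactly when the dimension is at least $d_m$.

In section 5 we repeat this obstacle at infinitely many scales, and we prove theorems \ref{Main1} and \ref{Main2}. To obtain a Lipschitz graph we replace the sphere by a half cylinder, at the cost of one dimension. Section 6 derives theorem \ref{Main3} from the cubic estimate.

\section{Preliminaries}

\subsection{Definitions}
We write $x=(x',t)\in\R^{d-1}\times\R$, and $B_r$ denotes the ball of radius $r$ centered at $0$. Functions in $W_0^{m,2}$ are extended by zero. We set
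\[
\alpha(u,v)=\int\nabla^mu\cdot\nabla^mv,\qquad N_r(u)=\fint_{B_r}|u|.
\]
For $d>2m$, the fundamental solution of $(-\Delta)^m$ is $\Gamma(x)=c|x|^{2m-d}$ with $c>0$, and $\dot W^{m,2}$ is the completion of $C_c^\infty(\R^d)$ with respect to $\alpha$. The capacity $\capa(E)$ of a compact set is the infimum of $\alpha(v,v)$ over the $v\in C_c^\infty(\R^d)$ which equal $1$ near $E$.

\begin{dfn}
A \emph{constraint} is a closed subspace $V\subseteq W^{m,2}(\R^d)$ such that $\eta V\subseteq V$ for all $\eta\in C_c^\infty(\R^d)$. A function $u\in W^{m,2}_{\loc}(B)$ is a \emph{$V$-solution} in a ball $B$ if $\eta u\in V$ for all $\eta\in C_c^\infty(B)$, and $\alpha(u,v)=0$ for all $v\in V$ with compact support in $B$. We say that $V$ is \emph{$\rho$-thin} in $B$ if it contains $C_c^\infty(B\cap\{|x'|>\rho\})$. The case $B=\R^d$ is allowed.
\end{dfn}

The main example is $V=W_0^{m,2}(\Omega)$. Note that weak limits in $W^{m,2}_{\loc}$ of $V$-solutions are $V$-solutions.

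\subsection{Lipschitz domains}
For a bounded Lipschitz domain $\Omega$ we set $\delta(x)=\dist(x,\partial\Omega)$ and $\Delta_r(Q)=B(Q,r)\cap\partial\Omega$. The function $v^*(P)$ is the supremum of $|v|$ over $\{x\in\Omega:|x-P|<2\delta(x)\}$. If $w\in W^{2,2}(\R^d)$ vanishes outside $\Omega$, we have Hardy's inequality
\begin{equation}\label{eq:Hardy}
\int_\Omega w^2\delta^{-4}\leq C\int_\Omega|\nabla^2w|^2,
\end{equation}
whose constant does not change when $\Omega$ is dilated. We will use the following results.

\begin{thm}\label{Known}
Let $m=2$, and let $\Omega$ be a bounded Lipschitz domain with connected boundary.
\begin{enumerate}[i)]
\item {\rm(\cite{DKV,Ver,PV95})} There is $\e>0$ such that $D_p$ is uniquely solvable for $|p-2|<\e$. For these $p$, the solution $u$ with data $F$ solves $D_p$, and $\|(\nabla u)^*\|_{L^p(\partial\Omega)}\leq C\|\nabla F\|_{L^p(\partial\Omega)}$.
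\item {\rm(\cite{KS})} For $1<p<\infty$, $D_p$ is uniquely solvable if and only if $R_{p/(p-1)}$ is.
\end{enumerate}
\end{thm}

\subsection{Reverse H\"older inequalities}
The next lemma is the usual self improvement of reverse H\"older inequalities \cite[chapter 6]{Giusti}. It also holds for small surface balls on a Lipschitz boundary.

\begin{lemma}\label{Gehring}
Let $1\leq p<s$ and $k>1$. Suppose that $0\leq f\in L^s_{\loc}(B)$ satisfies $(\fint_{B'}f^s)^{1/s}\leq C_0(\fint_{kB'}f^p)^{1/p}$ for all balls with $kB'\Subset B$. Then there is $s'>s$ such that, for every $\theta<1$,
\[
\left(\fint_{\theta B}f^{s'}\right)^{1/s'}\leq C\fint_Bf.
\]
Here $s'$ depends only on $d,p,s,k,C_0$, and $C$ also depends on $\theta$.
\end{lemma}

We also need Shen's real variable theorem \cite[theorem 3.2]{ShenLp}, in the following form.

\begin{thm}\label{RealVariable}
Let $2<p<s$ and $k>1$, and let $H\in L^2(\partial\Omega)$, $h\in L^p(\partial\Omega)$ be nonnegative. Suppose that on every small surface ball $\Delta$ we have $H\leq H_1+H_2$, where $H_1,H_2\geq0$ may depend on $\Delta$, and
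\[
\fint_\Delta H_1^2\leq C_0\fint_{k\Delta}h^2,\qquad\left(\fint_\Delta H_2^s\right)^{2/s}\leq C_0\fint_{k\Delta}(H^2+h^2).
\]
Then $\|H\|_{L^p(\partial\Omega)}\leq C\|H\|_{L^2(\partial\Omega)}+C\|h\|_{L^p(\partial\Omega)}$.
\end{thm}

\section{A priori estimates}
The constants in this section depend only on $d$ and $m$, except in proposition \ref{Cubic}.

\subsection{The Caccioppoli estimate}

\begin{lemma}\label{Caccioppoli}
If $u$ is a $V$-solution in $B_r$, then
\[
\sum_{j=0}^mr^j\left(\fint_{B_{r/2}}|\nabla^ju|^2\right)^{1/2}\leq CN_r(u).
\]
\end{lemma}
\begin{proof}
We may take $r=1$. Let $\eta\in C_c^\infty(B_{3/4})$ be a cutoff which equals $1$ in $B_{1/2}$, and set $b_j=\|\eta^j\nabla^ju\|_{L^2(B_{3/4})}$. Testing with $\eta^{2m}u$ gives $b_m\leq C\sum_{j<m}b_j$. For $0<j<m$, an integration by parts gives $b_j^2\leq Cb_{j-1}(b_j+b_{j+1})$, hence $b_j\leq\e b_m+C_\e b_0$ for any $\e>0$. So $b_j\leq Cb_0$ for all $j\leq m$.

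This holds in every smaller ball, so by Sobolev's inequality $|u|$ satisfies a reverse H\"older inequality. Lemma \ref{Gehring} then gives $b_0\leq CN_1(u)$.
\end{proof}

\subsection{Estimates near a thin obstacle}
In this subsection we assume that $d-1>2m$. We denote by $\chi_\rho=\chi_\rho(x')$ a cutoff which equals $1$ near $\{|x'|\leq\rho\}$, vanishes for $|x'|\geq2\rho$, and satisfies $|\nabla^j\chi_\rho|\leq C\rho^{-j}$.

\begin{lemma}\label{Tube}
Let $V$ be $\rho$-thin in $B_R$, and let $u$ be a $V$-solution in $B_R$. Then, for $\rho\leq r\leq R$ and $a\in\R$,
\begin{align}
N_r(u-a)&\leq CN_R(u-a)+C(\rho/r)^{1/2}|a|,\label{eq:Tube1}\\
\inf_{c\in\R}N_r(u-c)&\leq C\left((r/R)^{1/2}+(\rho/r)^{1/2}\right)N_R(u).\label{eq:Tube2}
\end{align}
\end{lemma}
\begin{proof}
Suppose first that $R=1$. Let $\eta\in C_c^\infty(B_{1/2})$ equal $1$ in $B_{1/4}$, and set $\nu=\eta(-\Delta)^mu$. Since $V$ is thin, $\left<\nu,\varphi\right>=\alpha(u,\chi_\rho\eta\varphi)$. The Leibniz rule, the Cauchy--Schwarz inequality and lemma \ref{Caccioppoli} show that $\nu=\sum_{|\beta|\leq m}\partial^\beta g_\beta$, where $g_\beta$ is supported in $B_{1/2}$ and
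\[
\|g_\beta\|_{L^1}\leq C\rho^{\frac{d-1}2-m}N_1(u)\leq C\rho^{1/2}N_1(u).
\]
The kernels $\partial^\beta\Gamma$ are locally integrable, so $N_1(\Gamma*\nu)\leq C\rho^{1/2}N_1(u)$. The function $v=u-\Gamma*\nu$ is polyharmonic in $B_{1/4}$. With $a'=v(0)$ and $\theta\leq1/8$, interior estimates for $v-a$ give
\begin{align*}
|a'-a|&\leq C_0N_1(u-a)+C\rho^{1/2}N_1(u),\\
N_\theta(u-a')&\leq C_0\theta N_1(u-a)+C\theta^{-d}\rho^{1/2}N_1(u),
\end{align*}
where we may assume that $C_0\geq1$. Fix $\theta$ with $C_0\theta\leq\theta^{1/2}$.

For general $R$, we apply this at the radii $r_j=\theta^jR\geq\rho$, starting from $a_0=a$. With $e_j=N_{r_j}(u-a_j)$ and $\e_j=(\rho/r_j)^{1/2}$, we obtain
\[
|a_{j+1}-a_j|\leq C_0e_j+C\e_j(e_j+|a_j|),\qquad e_{j+1}\leq\theta^{1/2}e_j+C\e_j(e_j+|a_j|).
\]
Hence $X_j=|a_j-a|+2C_0e_j$ satisfies $X_{j+1}\leq X_j+C\e_j(X_j+|a|)$. Since $\sum_{i<j}\e_i\leq C\e_j\leq C$, it follows that $X_j\leq CX_0+C\e_j|a|$, which gives \eqref{eq:Tube1}.

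For $a=0$ this shows that $e_j+|a_j|\leq CN_R(u)$. The recursion for $e_j$ then gives $e_j\leq C(\theta^{j/2}+\e_j)N_R(u)$, which is \eqref{eq:Tube2}.
\end{proof}

Next we produce solutions which are close to $1$. Fix $f_1\in C_c^\infty(B_2)$ with $f_1=1$ in $B_1$, and set $f_R(x)=f_1(x/R)$.

\begin{lemma}\label{Start}
Let $V$ be $\rho$-thin in $B_{2R}$, where $\rho\leq R$. Let $V'\subseteq V$ be a closed subspace of functions supported in $\overline{B_{5R}}$, which contains every $v\in V$ with compact support in $B_{2R}$. Then the $\alpha$-orthogonal projection $u$ of $f_R$ onto $V'$ is a $V$-solution in $B_R$, and $N_R(u-1)\leq C(\rho/R)^{1/2}$.
\end{lemma}
\begin{proof}
The first claim holds because $f_R$ is constant in $B_R$. Since $(1-\chi_\rho)f_R\in V'$, we have
\[
\alpha(u-f_R,u-f_R)\leq\alpha(\chi_\rho f_R,\chi_\rho f_R)\leq CR\rho^{d-1-2m}.
\]
Poincar\'e's inequality now gives $N_R(u-1)\leq C(\rho/R)^{(d-1-2m)/2}$.
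\end{proof}

\begin{cor}\label{Entire}
Let $V$ be $1$-thin in $\R^d$. There is a unique $V$-solution $u_V$ in $\R^d$ with $N_r(u_V-1)\to0$ as $r\to\infty$. It satisfies
\begin{equation}\label{eq:Entire}
\fint_{B(se_d,r)}|u_V-1|\leq Cr^{-1/2},\qquad r\geq1,\,\,s\in\R.
\end{equation}
Every $V$-solution $u$ in $\R^d$ with $\sup_{r\geq1}N_r(u)<\infty$ is a multiple of $u_V$.
\end{cor}
\begin{proof}
Let $R\to\infty$ in lemma \ref{Start}. By \eqref{eq:Tube1} and lemma \ref{Caccioppoli}, a subsequence converges weakly in $W^{m,2}_{\loc}$ to a solution with $N_r(u_V-1)\leq Cr^{-1/2}$. Uniqueness follows by letting $R\to\infty$ in \eqref{eq:Tube1} with $a=0$. So does \eqref{eq:Entire}, with $a=1$ and the center moved to $se_d$.

If $N_r(u)$ is bounded, then \eqref{eq:Tube2} gives constants $c_r$ with $N_r(u-c_r)=O(r^{-1/2})$. Then $c_{2r}-c_r=O(r^{-1/2})$, so $N_r(u-c)\to0$ for some $c$. By \eqref{eq:Tube1} again, $u=cu_V$.
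\end{proof}

\subsection{The cubic estimate}
In this subsection $m=2$ and $d\geq3$.

\begin{lemma}\label{Potentials}
Let $D\subseteq B_{16}$ be a smooth open set, and let $v\in W_0^{2,2}(D)$ be biharmonic in $D\cap B_8$. Let $\mu_\pm$ be the positive and negative parts of $-\Delta v$, and let $f_\pm\geq0$ be their Newtonian potentials, so that $-\Delta f_\pm=\mu_\pm$ and $v=f_+-f_-$. Then
\[
\|f_\pm^{3/2}\|_{W^{2,2}(B_1)}^2\leq C\|\Delta v\|_{L^2}^3,
\]
where $C$ depends only on $d$.
\end{lemma}
\begin{proof}
We may assume that $v\neq0$. Since $\int\Delta v=0$, both $f_+$ and $f_-$ are then positive. By boundary regularity in smooth domains, $\mu_\pm$ are locally bounded in $B_8$. So $f_\pm\in W^{2,s}_{\loc}(B_8)$ for all $s<\infty$, and all the integrals below are finite. Set $f=f_++f_-$ and $\mu=\mu_++\mu_-$.

We claim that, for every ball $B$ of radius $r$ with $2B\Subset B_8$,
\begin{equation}\label{eq:CubicCacc}
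r^4\int_Bf_\pm|\nabla^2f_\pm|^2+r^2\int_Bf|\nabla f|^2\leq C\int_{2B}f^3.
\end{equation}
After rescaling we may take $r=1$. Let $\psi\in C_c^\infty(2B)$ satisfy $0\leq\psi\leq1$, with $\psi=1$ in $B$. Summing over both signs, define
\begin{align*}
H&=\sum\int\psi^6f_\pm|\nabla^2f_\pm|^2,&Y&=\sum\int\psi^6\mu_\pm|\nabla f_\pm|^2,&Z&=\sum\int\psi^6f_\pm\mu_\pm^2,\\
T&=\sum\int\psi^5|\nabla f_\pm|^3,&J&=\sum\int\psi^4f|\nabla f_\pm|^2,&I&=\int\psi^2f^3.
\end{align*}

We first use the equation. The function $\psi^6(f_+^2-f_-^2)=\psi^6fv$ belongs to $W_0^{2,2}(D\cap B_8)$, hence
\[
0=\sum\int(\mu_\pm-\mu_\mp)\,(-\Delta)(\psi^6f_\pm^2).
\]
By Cauchy's inequality,
\[
-\Delta(\psi^6f_\pm^2)=2\psi^6f_\pm\mu_\pm-2\psi^6|\nabla f_\pm|^2+E_\pm,\qquad|E_\pm|\leq\tfrac12\psi^6|\nabla f_\pm|^2+C\psi^4f^2.
\]
Since $\mu_+\mu_-=0$, the product of this expression with $-\mu_\mp$ is at least $-C\psi^4\mu f^2$. Moreover,
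\[
\int\psi^4\mu f^2=2\int\psi^4f|\nabla f|^2-\frac13\int f^3\Delta\psi^4\leq C(J+I).
\]
Therefore
\begin{equation}\label{eq:FromEquation}
2Z\leq\tfrac52Y+C(J+I).
\end{equation}

Next, for smooth $w$ we have the identity
\[
\dive\left(2w\nabla^2w\nabla w-2w\Delta w\nabla w-|\nabla w|^2\nabla w\right)=2w|\nabla^2w|^2-2w(\Delta w)^2-3|\nabla w|^2\Delta w.
\]
By mollification it holds for $w=f_\pm$ in the sense of distributions. Integrating it against $\psi^6$, we obtain
\begin{equation}\label{eq:FromIdentity}
2H+3Y\leq2Z+C(HJ)^{1/2}+CT.
\end{equation}
Finally, writing $T=-\sum\int f_\pm\dive(\psi^5|\nabla f_\pm|\nabla f_\pm)$, and applying H\"older's inequality to $J$, we get
\begin{equation}\label{eq:Lower}
T\leq C(HJ)^{1/2}+CJ,\qquad J\leq CT^{2/3}I^{1/3}.
\end{equation}
Since $\frac52<3$, the estimates \eqref{eq:FromEquation}, \eqref{eq:FromIdentity} and the first part of \eqref{eq:Lower} give $H\leq C(J+I)$, and then $T\leq C(J+I)$. The second part gives $J\leq C(J+I)^{2/3}I^{1/3}$. So $H+J\leq CI$, which proves \eqref{eq:CubicCacc}.

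By \eqref{eq:CubicCacc} and Sobolev's inequality for $f^{3/2}$, the function $f$ satisfies a reverse H\"older inequality in $B_8$. Lemma \ref{Gehring} gives $\|f\|_{L^3(B_4)}\leq C\|f\|_{L^1(B_8)}\leq C\|\Delta v\|_{L^2}$. Hence
\begin{equation}\label{eq:HessianBound}
\int_{B_2}\left(f_\pm^3+f_\pm|\nabla^2f_\pm|^2\right)\leq C\|\Delta v\|_{L^2}^3.
\end{equation}

It remains to bound $|\nabla f_\pm|^4/f_\pm$. Let $M$ be the centered maximal operator. For every $s>0$,
\[
|\nabla f_\pm(x)|\leq C\int\frac{\mu_\pm(y)}{|x-y|^{d-1}}\,dy\leq CsM\mu_\pm(x)+Cs^{-1}f_\pm(x),
\]
which gives Hedberg's inequality $|\nabla f_\pm|^2\leq Cf_\pm M\mu_\pm$. In $B_1$ we have $M\mu_\pm\leq M(\mu_\pm1_{B_2})+C\|\Delta v\|_{L^2}$. Also $Mf_\pm\leq f_\pm$, because $f_\pm$ is superharmonic. The Fefferman--Stein inequality $\int(Mg)^2w\leq C\int g^2Mw$ \cite{FS} therefore gives
\[
\int_{B_1}\frac{|\nabla f_\pm|^4}{f_\pm}\leq C\int_{B_1}f_\pm(M\mu_\pm)^2\leq C\int_{B_2}f_\pm\mu_\pm^2+C\|\Delta v\|_{L^2}^3\leq C\|\Delta v\|_{L^2}^3.
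\]
Since $|\nabla^2f_\pm^{3/2}|^2\leq Cf_\pm|\nabla^2f_\pm|^2+C|\nabla f_\pm|^4/f_\pm$, this and \eqref{eq:HessianBound} complete the proof.
\end{proof}

\begin{prop}\label{Cubic}
Let $\Omega$ be a bounded Lipschitz domain, and let $u$ be a $W_0^{2,2}(\Omega)$-solution in $B(Q,64r)$. Then, with $C=C(\Omega)$,
\[
\int_{\Omega\cap B(Q,r)}|u|^3\delta^{-4}\leq Cr^{d-4}\left(\fint_{B(Q,64r)}|u|\right)^3.
\]
\end{prop}
\begin{proof}
We may assume that $Q=0$ and $r=1/2$. Let $\eta\in C_c^\infty(B_{16})$ equal $1$ in $B_8$. Exhaust $\Omega\cap B_{16}$ by smooth open sets $D_j$, and let $v_j$ be the $\alpha$-orthogonal projection of $\eta u$ onto $W_0^{2,2}(D_j)$. Then $v_j\to\eta u$ in $W^{2,2}$, and $v_j$ is biharmonic in $D_j\cap B_8$. By lemma \ref{Caccioppoli}, $\|\Delta v_j\|_{L^2}\leq CN_{32}(u)$.

Apply lemma \ref{Potentials} to $v_j$, and set $w=f_+^{3/2}-f_-^{3/2}$. Then $w$ vanishes outside $\Omega$, and $|w|\geq|v_j|^{3/2}$. Multiplying $w$ by a cutoff supported in $B_1$ and using \eqref{eq:Hardy}, we obtain
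\[
\int_{\Omega\cap B_{1/2}}|v_j|^3\delta^{-4}\leq C\|w\|_{W^{2,2}(B_1)}^2\leq CN_{32}(u)^3.
\]
We conclude by Fatou's lemma.
\end{proof}

\section{Capacitary potentials}
In the first two subsections we work in $\R^n$, where $n>2m$ and $m\geq2$. Later $n$ will be either $d-1$ or $d$.

\subsection{The sphere}
Let $\sigma$ be surface measure on the unit sphere $S^{n-1}$, and define
\[
A=A(m,n)=\prod_{i=0}^{m-2}\frac{n+2i}{2m+2i},\qquad U(x)=A\fint_{S^{n-1}}|x-y|^{2m-n}\,d\sigma(y).
\]
The function $U$ is continuous and belongs to $\dot W^{m,2}(\R^n)$. Moreover, $(-\Delta)^mU$ is a positive multiple of $\sigma$.

\begin{lemma}\label{Sphere}
We have $U=1$ on $S^{n-1}$ and $U(0)=A$. If $n\geq d_m$ then $A\geq2$, with equality only for $(m,n)=(2,8)$.
\end{lemma}
\begin{proof}
For $|x|=1$, let $I_k=\fint_{S^{n-1}}|x-y|^{2k-n}\,d\sigma(y)$. The substitution $s=|x-y|^2/4$ gives
\[
I_k=c_n4^k\int_0^1s^{k-\frac32}(1-s)^{\frac{n-3}2}\,ds,\qquad{\rm so}\qquad\frac{I_{k+1}}{I_k}=\frac{4(2k-1)}{n+2k-2}.
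\]
Newton's theorem gives $I_1=1$. Since $\prod_{k=1}^{m-1}(4k-2)=\prod_{i=0}^{m-2}(m+i)$, we obtain $I_m=1/A$.

The number $A$ increases strictly with $n$, and $A(2,n)=n/4$. For $m\geq3$, let
\[
a_m=A(m,2m+3)=\prod_{k=m}^{2m-2}\left(1+\frac3{2k}\right).
\]
Then $a_3=33/16>2$, and $a_{m+1}>a_m$ because $(1+\frac3{4m-2})(1+\frac3{4m})>1+\frac3{2m}$.
\end{proof}

In the other direction, $A(2,7)=7/4$ and $A(m,2m+2)=2-1/m$. So $A<2$ precisely in the dimensions of Maz'ya's theorem.

\subsection{Approximation by small balls}
For small $q>0$, define $\ell$ by $\ell^{n-1}=q^{n-2m+1}$. Since $m\geq2$, we have $\ell\to0$ and $q/\ell\to0$ as $q\to0$. Let $\{y_i\}$ be a maximal $\ell$-separated subset of $S^{n-1}$, and set
\[
S_q=\bigcup_i\overline{B(y_i,q)},\qquad S_q'=\bigcup_i\overline{B(y_i,2q)}.
\]
The balls in each union are disjoint, and there are at most $Cq^{2m-n-1}$ of them.

\begin{lemma}\label{Sieve}
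\begin{enumerate}[i)]
\item There is $\zeta_q\in C_c^\infty(\R^n)$, equal to $1$ near $S_q'$, such that $\|\zeta_q\varphi\|_{W^{m,2}}^2\leq Cq\|\varphi\|_{C^m}^2$ for every smooth $\varphi$ which vanishes on $S^{n-1}$.
\item If $v_q=0$ on $S_q$, and $v_q\to v$ weakly in $W^{m,2}_{\loc}(\R^n)$ along a sequence $q\to0$, then $v$ has zero trace on $S^{n-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\zeta_q$ be a sum of standard cutoffs supported in the balls $B(y_i,3q)$. In these balls $|\varphi|\leq Cq\|\varphi\|_{C^1}$, so the derivatives of $\zeta_q\varphi$ up to order $m$ are bounded by $Cq^{1-m}\|\varphi\|_{C^m}$. The balls have total volume at most $Cq^{2m-1}$, which proves (i).

For (ii), divide the sphere into the Voronoi cells of the $y_i$. Let $\sigma_q$ be the measure obtained by spreading the area of each cell uniformly over $B(y_i,q)$. Then $\sigma_q\to\sigma$ weakly. The mass $\sigma_q(B(x,r))$ is at most $Cr^{n-1}$ if $r\geq\ell$, and at most $C\ell^{n-1}\min\{1,(r/q)^n\}$ if $r\leq\ell$. In both cases it is at most $Cr^{n-2m+1}$, for $r\leq1$. The same bound holds for $\sigma$. So the region $|x-y|<r$ contributes $O(r)$, uniformly in $q$, to
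\[
\iint|x-y|^{2m-n}\,d(\sigma_q-\sigma)(x)\,d(\sigma_q-\sigma)(y).
\]
By weak convergence, this integral therefore tends to $0$. Hence $\sigma_q\to\sigma$ strongly in $W^{-m,2}$, and $\int\psi v\,d\sigma=\lim\int\psi v_q\,d\sigma_q=0$ for every $\psi\in C_c^\infty(\R^n)$.
\end{proof}

\begin{cor}\label{SievePotential}
Let $U_q$ minimize $\alpha(v,v)$ among the $v\in\dot W^{m,2}(\R^n)$ which equal $1$ on $S_q$. Then $U_q(0)\to A$ as $q\to0$, and $\liminf_{q\to0}\capa(S_q)>0$.
\end{cor}
\begin{proof}
The $U_q$ are bounded in $\dot W^{m,2}$ and polyharmonic off $S_q$. By lemma \ref{Sieve}, any weak limit $\tilde U$ has trace $1$ on the sphere, and $\alpha(\tilde U,\varphi)=0$ for all $\varphi\in C_c^\infty$ which vanish there. The same is true for $U$. Since these $\varphi$ are dense among the functions with zero trace, we get $\tilde U=U$. Interior estimates now give $U_q(0)\to U(0)$. Finally, $\capa(S_q)\geq\alpha(U_q,U_q)$, and $\liminf\alpha(U_q,U_q)\geq\alpha(U,U)>0$.
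\end{proof}

\subsection{The half cylinder}
We return to $\R^d$, with $n=d-1$. For $-\infty<h\leq\infty$, let $\Sigma_h=S^{n-1}\times(-\infty,h)$, and let $V_h$ consist of the functions in $W^{m,2}(\R^d)$ whose trace vanishes on $\Sigma_h$. No condition is imposed on their normal derivatives. The constraint $V_h$ is $1$-thin, and we write $u_h$ for the function $u_{V_h}$ of corollary \ref{Entire}. It is polyharmonic off $\overline{\Sigma_h}$, and in particular in $B_1$. By uniqueness,
\[
u_\infty(x)=1-U(x'),\qquad u_h(x)=u_0(x-he_d)\quad{\rm for}\,\,h<\infty.
\]

\begin{prop}\label{HalfCylinder}
There is $\kappa>0$ such that, as $h\to\infty$,
\[
u_h(0)=(1-A)\left(1+(\kappa+o(1))h^{2m-n}\right).
\]
In particular, if $d>d_m$, then $|u_h(0)|>1$ for all large finite $h$.
\end{prop}
\begin{proof}
The function $u_h$ is a $V_\infty$-solution in $B_h$. So \eqref{eq:Entire}, lemma \ref{Caccioppoli} and uniqueness show that
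\begin{equation}\label{eq:hLimit}
u_h\to u_\infty\quad{\rm weakly\,\,in}\,\,W^{m,2}_{\loc},\quad{\rm as}\,\,h\to\infty.
\end{equation}

We now study $w=u_0-u_\infty$ at large scales. Take $\psi\in C_c^\infty(-1,1)$ with $\sum_{i\in\mathbb Z}\psi(t-i)=1$, and set
\[
\nu_i=\psi(t-i)(-\Delta)^mw,\qquad b_i=\left<\nu_i,1\right>.
\]
The distribution $\nu_i$ is supported in $B(ie_d,2)$. By \eqref{eq:Entire} and lemma \ref{Caccioppoli}, the $\nu_i$ are bounded in $W^{-m,2}$. In $\{t>0\}$ we have $(-\Delta)^mw=(-\Delta)^mU$, so $b_i$ equals a constant $b>0$ for $i\geq1$. By \eqref{eq:hLimit}, $b_i\to0$ as $i\to-\infty$.

Write $\Gamma*\nu_i=b_i\Gamma(\cdot-ie_d)+E_i$. The functions $E_i$ are uniformly bounded in $L^1(B(ie_d,4))$. Outside this ball, Taylor's formula gives $|E_i(x)|\leq C|x-ie_d|^{2m-d-1}$. Hence
\[
\sum_iN_r(E_i)\leq Cr^{2m-d}=Cr^{2m-n-1},\qquad r\geq1.
\]
Since $d-2m\geq2$, the series $\tilde w=\sum_i\Gamma*\nu_i$ converges in $L^1_{\loc}$. Viewing its main terms as Riemann sums, we obtain that, as $h\to\infty$,
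\begin{equation}\label{eq:BlowDown}
h^{n-2m}\tilde w(hx)\to P(x)=b\int_0^\infty\Gamma(x-se_d)\,ds\quad{\rm in}\,\,L^1_{\loc}(\R^d).
\end{equation}
In particular $N_r(w-\tilde w)\to0$ as $r\to\infty$. Since $w-\tilde w$ is polyharmonic in $\R^d$, it follows that $w=\tilde w$.

Set $\kappa=P(-e_d)>0$, and consider
\[
W_h=h^{n-2m}(u_h-u_\infty)-\kappa u_\infty=h^{n-2m}w(\cdot-he_d)-\kappa u_\infty,
\]
which is a $V_\infty$-solution in $B_h$. The function $P$ is smooth near $-e_d$, so \eqref{eq:BlowDown} and \eqref{eq:Entire} give $\limsup_{h\to\infty}N_{\theta h}(W_h)\leq C\theta$ for every $\theta<1/2$. By interior estimates and \eqref{eq:Tube1},
\[
|W_h(0)|\leq CN_1(W_h)\leq CN_{\theta h}(W_h).
\]
Thus $W_h(0)\to0$. Since $u_\infty(0)=1-A$, this is the stated expansion. The last claim follows from lemma \ref{Sphere}.
\end{proof}

\section{The classical Dirichlet problem}

\subsection{Construction of the domain}
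Let $d>d_m$ and $n=d-1$, and fix a finite $h>0$ with $|u_h(0)|>1$. For small $q>0$, set $R=q^{-1/2}$ and
\[
\phi_0(x')=h-q^{-3}\dist(x',S_q),\qquad\phi(x')=\sup_{j\geq0}q^j\phi_0(q^{-j}x').
\]
Each function in the supremum is $q^{-3}$-Lipschitz and at most $h$, so the same is true for $\phi$. Also $\phi(0)=0$. We define
\[
K=\{t\leq\phi(x')\},\qquad V^q=W_0^{m,2}(\R^d\setminus K).
\]
The set $K$ consists of a ring of steep spikes at each of the scales $q^j$.

\begin{lemma}\label{Geometry}
If $q$ is small, then the following hold.
\begin{enumerate}[i)]
\item $S_q\times(-\infty,h]\subseteq K$.
\item If $(x',t)\in K$ and $|t|\leq5R$, then $t\leq h$, and either $x'\in S_q'$ or $|x'|\leq3q$. In particular, $V^q$ is $2$-thin in $B_{5R}$, and $3q$-thin in $B_{1/2}$.
\item $(q^{-1}K)\cap B_R=K\cap B_R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds because $\phi_0=h$ on $S_q$. In (ii), there is $j\geq0$ with $q^j\phi_0(q^{-j}x')\geq-6R$, and then $\dist(x',q^jS_q)\leq q^3(h+6R)\leq q$. The two alternatives correspond to $j=0$ and $j\geq1$. For (iii), the set $q^{-1}K$ is the subgraph of $\max\{\phi(x'),q^{-1}\phi_0(qx')\}$, and the second function is less than $-R$ when $|x'|\leq R$.
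\end{proof}

\begin{lemma}\label{Limit}
Along a sequence $q\to0$, let $v_q$ be a $V^q$-solution in $B_R$, where $R=q^{-1/2}$. If $v_q\to v$ weakly in $W^{m,2}_{\loc}(\R^d)$, then $v$ is a $V_h$-solution in $\R^d$.
\end{lemma}
\begin{proof}
For $\psi\in C_c^\infty(-\infty,h)$, the function $\int v_q(x',t)\psi(t)\,dt$ vanishes on $S_q$. So lemma \ref{Sieve} shows that $v$ has zero trace on $\Sigma_h$.

Now let $\varphi\in C_c^\infty(\R^d)$ vanish on $\Sigma_{h'}$, for some $h'>h$. Choose a smooth $\psi(t)$ which equals $1$ near $(-\infty,h]$ and vanishes for $t\geq h'$, and set
\[
\varphi_q=\left(1-\zeta_q(x')\psi(t)-\chi_{3q}(x')\right)\varphi.
\]
By lemma \ref{Geometry}, $\varphi_q\in C_c^\infty(B_R\setminus K)$ for small $q$. By lemma \ref{Sieve}, and since $n>2m$, we have $\varphi_q\to\varphi$ in $W^{m,2}$. Hence $\alpha(v,\varphi)=\lim\alpha(v_q,\varphi_q)=0$.

It remains to note that every compactly supported $z\in V_h$ is a limit of such functions $\varphi$, with supports in a fixed ball. Indeed, translate $z$ slightly upward, and take a smooth average over small translations in $t$ and small rotations in $x'$. The trace on $\Sigma_\infty$ is then smooth, and it vanishes on some $\Sigma_{h'}$. After subtracting a smooth extension of this trace, we are left with a function of zero trace on the whole cylinder. Such a function is a limit of smooth functions of zero trace.
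\end{proof}

\subsection{An unbounded solution}
The next proposition shows that a solution grows by a definite factor across each ring of spikes.

\begin{prop}\label{Step}
There are $\e\in(0,\frac12)$ and $\beta>1$ with the following property, for all small $q$. If $u$ is a $V^q$-solution in $B_R$ with $N_R(u-1)\leq\e$, then $N_{qR}(u-c)\leq\e$ for some constant $c$ with $|c|\geq\beta$.
\end{prop}
\begin{proof}
Let $C_1$ be the constant in \eqref{eq:Tube1}, and choose $\e$ so small that $\beta=(1-C_1\e)|u_h(0)|>1$. Suppose that the conclusion fails for solutions $v_q$, along a sequence $q\to0$. By \eqref{eq:Tube1},
\[
N_r(v_q-1)\leq C_1\e+Cr^{-1/2},\qquad2\leq r\leq R.
\]
By lemmas \ref{Caccioppoli} and \ref{Limit}, a subsequence converges weakly in $W^{m,2}_{\loc}$, and strongly in $L^1_{\loc}$, to a $V_h$-solution which satisfies the same bound. By corollary \ref{Entire} this limit is $au_h$ for some constant $a$, and letting $r\to\infty$ gives $|a-1|\leq C_1\e$.

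Set $c=au_h(0)$, so that $|c|\geq\beta$. Since $u_h$ is smooth near $0$, we have $\lim_{q\to0}N_\theta(v_q-c)\leq C\theta$ for $\theta<1/2$. The constraint $V^q$ is $3q$-thin in $B_\theta$, and $qR=q^{1/2}$. So \eqref{eq:Tube1} gives
\[
N_{qR}(v_q-c)\leq C_1N_\theta(v_q-c)+Cq^{1/4}|c|.
\]
This is less than $\e$ if we take first $\theta$ and then $q$ small, which is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{Main1}]
Fix a small $q$, and let
\[
\Omega=\left\{(x',t):|x'|<3R,\,\,\max\{\phi(x'),-3R\}<t<3R\right\}.
\]
This is a bounded Lipschitz domain contained in $B_{5R}$, with $0\in\partial\Omega$. Apply lemma \ref{Start} with $V=V^q$, $V'=W_0^{m,2}(\Omega)$ and $\rho=2$. It shows that the $W_0^{m,2}(\Omega)$ solution of $(-\Delta)^mu=(-\Delta)^mf_R$ satisfies $N_R(u-1)\leq CR^{-1/2}<\e/2$.

The right hand side vanishes in $B_R$. We replace it by a function $g\in C_c^\infty(\Omega\setminus\overline{B_R})$ which is close to it in $L^2(\Omega)$. The new solution $u$ is a $V^q$-solution in $B_R$, with $N_R(u-1)\leq\e$.

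Let $c$ be given by proposition \ref{Step}. By part (iii) of lemma \ref{Geometry}, the function $u(qx)/c$ again satisfies the hypotheses of that proposition. By induction, there are constants $c_j$ with
\[
|c_j|\geq\beta^j,\qquad N_{q^jR}(u-c_j)\leq\e|c_j|.
\]
Hence $N_{q^jR}(u)\geq\beta^j/2$, and the stated bound follows with $\gamma=\log\beta/\log(1/q)$.

Finally, $F=\Gamma*g$ is smooth in $\R^d$, and the solution with data $F$ is $F-u$, which is unbounded. An estimate $|G(x,y)|\leq C|x-y|^{2m-d}$ would imply that $u$ is bounded, so no such estimate holds.
\end{proof}

\subsection{The Wiener test}
When the boundary is not required to be a graph, we can use the sphere itself, and we gain one dimension.

\begin{proof}[Proof of theorem \ref{Main2}]
Take $n=d\geq d_m$, so that $A\geq2$. By corollary \ref{SievePotential}, we can choose $q_k$ for $k\geq0$ such that
\[
|1-U_{q_k}(0)|>(A-1)(1-2^{-k-1}),\qquad\capa(S_{q_k})\geq c>0.
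\]
Let $\Omega_0=B_1$, let $v_0\in C_c^\infty(B_1)$ equal $1$ in $B_{1/2}$, and set $g=(-\Delta)^mv_0$. We will choose radii $r_k$, and set $\Omega_{k+1}=\Omega_k\setminus r_kS_{q_k}$. We denote by $v_k\in W_0^{m,2}(\Omega_k)$ the solution of $(-\Delta)^mv_k=g$.

Suppose that $\Omega_k$ has been chosen, and consider $w=v_k-v_{k+1}$ as $r=r_k\to0$. The function $v_k$ is smooth near $0$, and $v_{k+1}$ is its projection onto $W_0^{m,2}(\Omega_{k+1})$. Comparing with $(1-f_{2r})v_k$, we get $\alpha(w,w)\leq C_kr^{d-2m}$. So $w\to0$ in $W^{m,2}$, while $w(r\,\cdot)$ is bounded in $\dot W^{m,2}$. Any weak limit of $w(r\,\cdot)$ equals $v_k(0)$ on $S_{q_k}$ and is polyharmonic off this set, so it equals $v_k(0)U_{q_k}$. Hence
\[
v_{k+1}(0)\to(1-U_{q_k}(0))\,v_k(0)\quad{\rm as}\,\,r_k\to0.
\]

Now choose $x_k\neq0$ such that $B_{2|x_k|}\subseteq\Omega_k\cap B_{1/2}$ and $|v_k(x_k)|\geq|v_k(0)|/2$. Then choose $r_k<|x_k|/4$ so small that $\|v_{k+1}-v_k\|_{W^{m,2}}\leq2^{-k}$, and
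\[
|v_{k+1}(0)|\geq(A-1)(1-2^{-k-1})|v_k(0)|,\qquad|v_{k+1}(x_i)-v_k(x_i)|\leq2^{-k-3}|v_i(0)|\quad{\rm for}\,\,i\leq k.
\]
The last condition can be met by interior estimates in the balls $B(x_i,|x_i|/2)$.

Let $\Omega=\bigcap_k\Omega_k\setminus\{0\}$ and $u=\lim v_k$. Then $g\in C_c^\infty(\Omega)$, and $(-\Delta)^mu=g$ in $\Omega$. The function $u$ belongs to every $W_0^{m,2}(\Omega_k)$. Since $d>2m$, we have $f_ru\to0$ in $W^{m,2}$ as $r\to0$, and therefore $u\in W_0^{m,2}(\Omega)$. Moreover $x_i\to0$, and
\[
|u(x_i)|\geq\tfrac14|v_i(0)|\geq c(A-1)^i.
\]
So $0$ is irregular, and $u$ is unbounded when $A>2$. On the other hand, $\capa(r_kS_{q_k})\geq cr_k^{d-2m}$. Thus each of the disjoint intervals $(2r_k,4r_k)$ contributes at least a fixed positive amount to the integral in \eqref{eq:Wiener}, which therefore diverges.
\end{proof}

\section{The Dirichlet and Regularity problems in $L^p$}
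In this section $m=2$, and $\Omega$ is as in theorem \ref{Main3}. It is convenient to work with the maximal function
\[
\mathcal Nu(P)=\sup_{x\in\Omega}\left(\frac{\delta(x)}{|x-P|}\right)^d|\nabla u(x)|,\qquad P\in\partial\Omega.
\]
Clearly $(\nabla u)^*\leq C\mathcal Nu$. Conversely, $|\nabla u(x)|\leq(\nabla u)^*$ on the surface ball of radius $\delta(x)$ around a point of $\partial\Omega$ closest to $x$. So $\mathcal Nu$ is bounded by a multiple of the Hardy--Littlewood maximal function of $(\nabla u)^*$. By theorem \ref{Known}, the solution $u$ with data $F$ therefore satisfies
\begin{equation}\label{eq:L2}
\|\mathcal Nu\|_{L^2(\partial\Omega)}\leq C\|\nabla F\|_{L^2(\partial\Omega)}.
\end{equation}

\subsection{The reverse H\"older inequality}

\begin{lemma}\label{RH}
There are $s>3$ and $k>1$ with the following property, for $Q\in\partial\Omega$ and small $r$. If $v$ is the solution with data $F$, and $F=0$ in $B(Q,kr)$, then
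\[
\left(\fint_{\Delta_r(Q)}(\mathcal Nv)^s\right)^{1/s}\leq C\fint_{\Delta_{kr}(Q)}\mathcal Nv.
\]
\end{lemma}
\begin{proof}
By lemma \ref{Gehring}, it is enough to prove this with $s=3$. Let $\mathcal N_1$ and $\mathcal N_2$ be the parts of the supremum in $\mathcal Nv$ where $|x-Q|<2r$ and $|x-Q|\geq2r$, respectively. The values of $\mathcal N_2$ at any two points of $\Delta_r(Q)$ are comparable, so $\mathcal N_2\leq C\fint_{\Delta_r(Q)}\mathcal Nv$ there.

By interior estimates, $|\nabla v(x)|^3\leq C\int_{B(x,\delta(x)/2)}|v|^3\delta^{-3-d}$. Hence
\[
\mathcal N_1(P)^3\leq C\int_{\Omega\cap B(Q,3r)}\frac{|v(y)|^3}{\delta(y)^{3+d}}\left(\frac{\delta(y)}{|y-P|}\right)^{3d}dy.
\]
The integral of the last factor over $P\in\partial\Omega$ is at most $C\delta(y)^{d-1}$. If $k>192$, then $v$, extended by zero, is a $W_0^{2,2}(\Omega)$-solution in $B(Q,192r)$. So proposition \ref{Cubic} gives
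\[
\fint_{\Delta_r(Q)}\mathcal N_1^3\leq Cr^{1-d}\int_{\Omega\cap B(Q,3r)}|v|^3\delta^{-4}\leq C\left(\frac1r\fint_{B(Q,192r)}|v|\right)^3.
\]
Finally, $v$ vanishes on $\Delta_{kr}(Q)$. Integrating $\nabla v$ along vertical segments in a coordinate cylinder, we get $\fint_{B(Q,192r)}|v|\leq Cr\fint_{\Delta_{kr}(Q)}\mathcal Nv$, provided that $k$ is large in terms of the Lipschitz constant.
\end{proof}

\subsection{Solvability}

\begin{proof}[Proof of theorem \ref{Main3}]
Let $s,k$ be as in lemma \ref{RH}, let $2<p<s$, and let $u$ be the solution with data $F$. Given a small surface ball $\Delta_r(Q)$, let $a$ be the average of $F$ over $\Delta_{2kr}(Q)$. Let $\eta\in C_c^\infty(B(Q,2kr))$ equal $1$ in $B(Q,kr)$, with $|\nabla\eta|\leq C/r$. Then
\[
u=a+w+v,
\]
where $w$ and $v$ are the solutions with data $\eta(F-a)$ and $(1-\eta)(F-a)$.

By \eqref{eq:L2} and Poincar\'e's inequality on $\partial\Omega$, there is $k'\geq2k$ such that
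\[
\int_{\partial\Omega}(\mathcal Nw)^2\leq C\int_{\Delta_{k'r}(Q)}|\nabla F|^2.
\]
Since $\mathcal Nv\leq\mathcal Nu+\mathcal Nw$, lemma \ref{RH} then gives
\[
\left(\fint_{\Delta_r(Q)}(\mathcal Nv)^s\right)^{2/s}\leq C\fint_{\Delta_{k'r}(Q)}\left((\mathcal Nu)^2+|\nabla F|^2\right).
\]
Thus theorem \ref{RealVariable} applies with $H=\mathcal Nu$, $H_1=\mathcal Nw$, $H_2=\mathcal Nv$ and $h=|\nabla F|$. Together with \eqref{eq:L2}, it shows that
\[
\|(\nabla u)^*\|_{L^p(\partial\Omega)}\leq C\|\nabla F\|_{L^p(\partial\Omega)}.
\]
Existence for $D_p$ follows by density of smooth data, and uniqueness follows from uniqueness for $D_2$. With part (i) of theorem \ref{Known}, we conclude that $D_p$ is uniquely solvable for $2-\e<p<s$, where $s>3$. Part (ii) of the same theorem gives the stated range for $R_p$.
\end{proof}

\end{document}
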